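\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\dd}{{\mathbb D}}
\newcommand{\map}{\dasharrow}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\bend}{\operatorname{bend}}
\newcommand{\tsum}{{\textstyle\sum}}

\begin{document}

\title{Degenerations with a component of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a 1-parameter family of compact complex surfaces is Moishezon, with smooth fibers of general type, as soon as one component of its central fiber is of general type. This settles a conjecture of Koll\'ar in relative dimension 2.
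\end{abstract}

\maketitle

\tableofcontents

By a {\it degeneration} we mean a proper, surjective morphism $g:X\to\dd$ from a complex manifold to a disc, whose fibers $X_s$ are connected, and smooth for $s\neq 0$. We shrink $\dd$ whenever convenient. A degeneration is {\it Moishezon} if it is bimeromorphic over $\dd$ to a projective one.

For degenerations of surfaces, we show that a single component of general type in $X_0$ forces the whole family to be Moishezon. Nothing is assumed about the other components or about the smooth fibers.

The results are stated in Section~\ref{sec.1}. After some preparation in Sections~\ref{sec.2}--\ref{sec.3}, the main construction is carried out in Sections~\ref{sec.4}--\ref{sec.5}. It is applied to degenerations in Section~\ref{sec.6}.

\section{The conjecture and the results}\label{sec.1}

The following is \cite[Conj.4]{Kol22}. For smooth $X_0$ it is the old question whether general type is an open condition; see \cite[4.1]{Kol22} for its history.

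\begin{conj}\label{main.conj}
If the central fiber of a degeneration $g:X\to\dd$ has an irreducible component of general type, then $X_s$ is of general type for $s\neq 0$ and $g$ is Moishezon.
\end{conj}

\begin{thm}\label{main.thm}
Conjecture~\ref{main.conj} holds for degenerations of surfaces.
\end{thm}

{\it Comments \ref{main.thm}.1.} Earlier results assume either that $X_0$ is mildly singular or that its components are algebraic. Smooth families of surfaces are treated in \cite{Iit70}, and projective $X_0$ with canonical singularities in \cite{Kol21}. If $g$ is already known to be Moishezon, then the conjecture follows from \cite[Sec.VI.4]{Nak04}; see also \cite{Tak07}. For surfaces with trivial canonical class, it follows from \cite{Kul77, PP81}, provided all components of $X_0$ are algebraic.

Once non-algebraic components are allowed, two natural variants of the theorem are false. The Kodaira dimension of a component of $X_0$ can exceed that of $X_s$ \cite{Nis83}, and a degeneration of rational surfaces need not be Moishezon; see \cite{Loo81} and \cite[Exmp.14]{Kol22}. So the theorem has content even when the $X_s$ are rational or K3 surfaces. It also applies when they are of class VII.
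\medskip

The main step is a numerical statement about $X_0$ alone. Let $V=\cup V_i$ be a compact, connected, simple normal crossing ({\it snc}) surface. Its {\it double curves} are the connected components of the $V_i\cap V_j$, and $D_i\subset V_i$ denotes the sum of those on $V_i$. We say that $V$ satisfies the {\it triple point formula} if, for every double curve $C\subset V_i\cap V_j$,
$$
(C^2)_{V_i}+(C^2)_{V_j}+\#\{\mbox{triple points on } C\}=0.
$$
This holds whenever $V$ is the central fiber of a degeneration.

\begin{thm}\label{num.thm}
Let $V=\cup V_i$ be a compact, connected, snc surface that satisfies the triple point formula. Assume that some component $Y$ is of general type, and let $c>0$ be the self-intersection of the canonical class of its minimal model. Then there are classes $M_i\in H^2(V_i,\RR)$ such that
\begin{enumerate}
\item $M_i\cdot C=M_j\cdot C$ for every double curve $C\subset V_i\cap V_j$,
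\item $\sum_i M_i^2\geq c$, and
\item $\sum_i M_i\cdot (K_{V_i}+D_i)\geq c$.
\end{enumerate}
\end{thm}

In higher dimensions we get the conjecture for every degeneration that carries enough meromorphic functions.

\begin{cor}\label{high.cor}
Conjecture~\ref{main.conj} holds in relative dimension $n\geq 2$ whenever there is a dominant meromorphic map $X\map \dd\times\PP^{n-2}$ over $\dd$.
\end{cor}

{\it Comments \ref{high.cor}.1.} We do not prove Conjecture~\ref{main.conj} in general for $n\geq 3$, not even for smooth $X_0$. Our method relies on the smoothness of minimal models of surfaces, which makes all the slopes below integers.

\begin{say}[Plan of the proof]
One would like to run the semi-stable minimal model program, but without projectivity there may be nothing to contract. Instead we twist $K_X$ by a divisor supported on $X_0$. As in the theory of tropical complexes \cite{Car13}, such a divisor is a piecewise linear function $\delta$ on the dual complex. When the $X_s$ have trivial canonical class, the multiplicities of a canonical divisor give such a function, and it guides the constructions of \cite{Kul77, PP81}. We have no canonical divisor, so we build $\delta$ in the order of increasing values, starting at $Y$.

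When we arrive at a component $S$, the twisted class has the form $K_S+\Delta$, where $\Delta$ is supported on the curves along which we arrived. Since $\Delta$ is an integral divisor, a $(-1)$-curve of negative degree is disjoint from it. So we can correct the class without changing what was done earlier. The $(-1)$-curves that are not double curves are accounted for by adding new cells to the complex. We show that the process stops, and then remove the new cells by summation by parts.
\end{say}

\section{Adjoint divisors on surfaces}\label{sec.2}

We use \cite{BHPV04} for the classification of surfaces. A class is called {\it nef} if it has nonnegative degree on every curve; on a non-algebraic surface its square may be negative. The {\it exceptional classes} of a composite of point blow-ups are the total transforms of the exceptional curves.

\begin{lem}\label{surf.lem}
Let $S$ be a smooth, compact, complex surface and $\Delta$ an effective, non-reduced divisor with snc support. Assume that $L:=K_S+\Delta$ has nonnegative degree on every component of $\Delta$, and that every $(-1)$-curve meets $\Delta$. Then $L$ is nef, and
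\begin{enumerate}
\item either $L^2\geq 0$,
\item or $S$ is of class VII, $L^2=K_S\cdot L=-m<0$, the degree of $L$ on every irreducible curve is $0$ or $m$, and it is $0$ on the components of $\Delta$.
\end{enumerate}
\end{lem}

Proof. If $C$ is irreducible and $L\cdot C<0$, then $C\not\subset\Delta$ and $K_S\cdot C<0$. It is not a $(-1)$-curve, since then $L\cdot C=-1+\Delta\cdot C\geq 0$. Thus $C^2\geq 0$ and $S$ is projective. Pick an $L$-negative extremal ray. It is not spanned by a component of $\Delta$, so it is $\Delta$-nonnegative and $K_S$-negative. Hence $S$ is $\PP^2$, or a $\PP^1$-bundle with $L$-negative fibers. In the first case $L$ is negative on $\Delta$. In the second case $\Delta$ contains no fiber and has degree $\leq 1$ on the fibers, so it is reduced. Both are impossible, so $L$ is nef.

This gives (1) if $S$ is projective, or if a positive multiple of $L$ is numerically equivalent to an effective divisor. Assume that neither holds. Then $S$ is of class VII. Thus $b_1=h^1(\OO_S)=1$, $\chi(\OO_S)=0$, $K_S^2=-b_2$, and the intersection form is negative definite. By \cite{Don87} it is diagonal, so $H^2(S,\ZZ)/(\mbox{torsion})$ has an orthogonal basis $u_i$ such that $u_i^2=-1$ and $K_S=\sum u_i$. Writing $L=\sum l_iu_i$ we get
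$$
0\leq L\cdot\Delta=-\tsum\, l_i(l_i-1).
$$
Therefore $l_i\in\{0,1\}$, $L^2=K_S\cdot L$, and $L$ has degree 0 on every component of $\Delta$.

Next we find a numerically trivial, effective divisor. Let $\Delta_1$ be a non-reduced connected component of $\Delta$. Then $\chi(\OO_{\Delta_1})=0$. For every $F\in\pic^0(S)$, Serre duality and our assumption give
$$
H^2\bigl(S,F(-\Delta_1)\bigr)=H^2(S,F)=0.
\eqno{(\ref{surf.lem}.3)}
$$
Thus $H^1(\OO_S)\to H^1(\OO_{\Delta_1})$ is onto, so it is an isomorphism and $h^0(\OO_{\Delta_1})=1$. In particular, the generator of $H^1(S,\ZZ)$ has nonzero restriction to $\Delta_1$. So $\Delta_1$ contains a reduced curve $Z$ that is smooth of positive genus, or a cycle of rational curves. Since $H^1(\OO_S)\to H^1(\OO_Z)$ is onto, $Z$ has arithmetic genus 1 and $\pic^0(S)\to\pic^0(Z)$ is onto.

Both $K_S+Z$ and $K_S+\Delta_1$ have degree 0 on the components of $Z$, hence so does $R:=\Delta_1-Z\neq 0$. Choose $F\in\pic^0(S)$ such that $F|_Z\cong\OO_Z(R)$. The subsheaf $F\otimes\OO_Z(-R)\subset F|_{\Delta_1}$ has a nonzero section, which vanishes along $R$. Thus $F$ is nontrivial and $h^1(F|_{\Delta_1})=h^0(F|_{\Delta_1})>0$. By (\ref{surf.lem}.3) we get that $h^0(S,F)=h^1(S,F)>0$. A section of $F$ defines the required divisor, and it is nonzero.

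Let $\sigma:S\to S_0$ be the minimal model. Its exceptional classes are effective and they are among the $u_i$, so their coefficients $l_i$ are 0. Hence $L\equiv\sigma^*(K_{S_0}+\sigma_*\Delta)$, and we may assume that $m:=b_2(S_0)>0$. Minimal class VII surfaces with $b_2=m>0$ and with a nonzero divisor of square 0 are classified in \cite{Eno81}; see also \cite{Nak84}. The curves on $S_0$ are the components of a numerically trivial cycle $Z_0$, on each of which $K_{S_0}$ has degree 0, and possibly one elliptic curve $E$, which is disjoint from $Z_0$ and has $E^2=-m$.

Being nef, $K_{S_0}+\sigma_*\Delta$ has degree 0 on the components of $Z_0$. So the part of $\sigma_*\Delta$ supported on $Z_0$ has square 0, hence it is numerically trivial. Thus $L\equiv\sigma^*(K_{S_0}+aE)$. If $a>0$ then $(K_{S_0}+aE)\cdot E=0$, which gives $a=1$ and $L^2=0$. Otherwise $L\equiv\sigma^*K_{S_0}$ and (2) holds. \qed

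\begin{cor}\label{zar.cor}
Let $S$ be a smooth, compact, complex surface, $D\subset S$ an snc curve and $\Delta$ an effective divisor supported on $D$. Assume either that $\Delta=0$ and $S$ is of general type, or that $\Delta$ is non-reduced and $K_S+\Delta$ has nonnegative degree on its components. Then, in an orthogonal sum $H$ of $H^2(S,\RR)$ and a negative definite space, we can write
$$
K_S+\Delta=P+\tsum_{C\subset D}\, c_C\,C+\tsum_\beta\, n_\beta e_\beta
$$
with integers $c_C\geq 0$ and $n_\beta\geq 1$, such that the following hold.
\begin{enumerate}
\item $c_C=0$ if $C$ meets $\Delta$.
\item The $e_\beta$ are orthogonal to each other and to $P$, and $e_\beta^2=K_S\cdot e_\beta=-1$.
\item $e_\beta\cdot C$ is a nonnegative integer for $C\subset D$, and it is $0$ for $C\subset\Delta$.
\item $P$ is nef and $P^2\geq 0$. If $\Delta=0$ then $P$ is the pull-back of the canonical class of the minimal model.
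\item If $S$ is projective then $H=H^2(S,\RR)$, and the $e_\beta$ are exceptional classes of a birational morphism, belonging to curves that are not contained in $D$.
\end{enumerate}
\end{cor}

Proof. Contract $(-1)$-curves disjoint from $\Delta$ as long as possible. We get $K_S+\Delta=L+\sum e_\alpha$, where the $e_\alpha$ are the exceptional classes and $L$ is the pull-back of $K+\Delta$ from the contracted surface. Each $e_\alpha$ is the sum of an irreducible curve $E_\alpha$ and of some classes $e_{\alpha'}$ that belong to later blow-ups. Substitute this expression, repeatedly, whenever $E_\alpha\subset D$. What remains is a combination of components of $D$ and of those $e_\beta$ for which $E_\beta\not\subset D$. Note that $e_\beta\cdot C\geq 0$ for every irreducible curve $C\neq E_\beta$. If $L^2\geq 0$, we take $P:=L$.

Otherwise we are in case (\ref{surf.lem}.2). Choose $\eta_1,\dots,\eta_m$ in an auxiliary negative definite space such that $\sum\eta_i=0$, $\eta_i^2=\frac1m-1$ and $\eta_i\cdot\eta_j=\frac1m$ for $i\neq j$. Take $P:=0$, and add the classes $\frac1mL+\eta_i$ to the $e_\beta$, each with coefficient 1. \qed

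\section{Dual complexes}\label{sec.3}

Fix $V$ as in (\ref{num.thm}). The constructions of Sections~\ref{sec.3}--\ref{sec.5} use only intersection numbers. The auxiliary surfaces that appear are not glued to each other.

\begin{defn}[Degrees along segments]\label{deg.defn}
The {\it dual complex} $\Sigma$ has a vertex for each $V_i$, an edge for each double curve and a triangle for each triple point. We view these as unimodular lattice simplices. Later we add further edges and 2-dimensional cells, called {\it faces.} Each cell is a convex polyhedron with a lattice in its tangent space. The derivative of a function $f$ along a vector $w$ is denoted by $\partial_wf$.

Let $I$ be a segment with primitive tangent vector $\nu$, lying in an edge or in the interior of a face. Near a general point of $I$, the complex is a union of $k\geq 0$ half planes. Choose a vector $w_j$ pointing into the $j$th half plane such that $\nu,w_j$ is a lattice basis. We assign to $I$ a genus $\gamma$ and an integer $s=s(\nu;w_1,\dots,w_k)$. Replacing $w_j$ by $w_j+\nu$ lowers $s$ by 1, and replacing $\nu$ by $-\nu$ changes its sign.
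\begin{enumerate}
\item In the interior of a face, $\gamma=0$ and $w_1+w_2+s\nu=0$.
\item Let $I$ lie on the edge of a double curve $C\subset V_i\cap V_j$. Then $\gamma$ is the genus of $C$. If $\nu$ and $w_1,\dots,w_k$ are the edge vectors starting at $V_i$, then $s=(C^2)_{V_i}$.
\end{enumerate}
The triple point formula says that starting at $V_j$ gives the same assignment. If $f$ is linear on each half plane, we set
$$
\deg_If:=s\,\partial_\nu f+\tsum_j\,\partial_{w_j}f
\quad\mbox{and}\quad
d_I(f):=2\gamma-2+k-\deg_If.
$$
These do not depend on the choices. In case (1) we write $\bend_If:=-\deg_If$. It is nonnegative iff $f$ is concave across $I$.
\end{defn}

\begin{defn}[Sheets]\label{sheet.defn}
A {\it sheet} is a face $J\times[0,\infty)$, whose {\it base} $J$ is a segment or a half line. Its {\it vertical vector} is $\mu:=(0,1)$. We attach a sheet by gluing its base to a segment in an edge or in the interior of a face. There is then one more half plane along $J$. We declare that $\gamma$ and $s$ are unchanged, provided we use $w=\mu$ for the new half plane.

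A vertical side of a sheet is either left {\it free,} or it is glued to a {\it vertical edge} $\{x\}\times[0,\infty)$. Free sides do not count as edges. Vertical edges have genus 0, and their $s$ is specified when they are created.

For a segment $I$ in the interior of a face, $\bend_I f$ still refers to that face only. Thus
$$
\bend_If=d_I(f)+\tsum\,(\partial_\mu f-1),
\eqno{(\ref{sheet.defn}.1)}
$$
where we sum over the sheets attached along $I$.
\end{defn}

\begin{defn}[Local surfaces]\label{loc.defn}
A {\it local surface} at a point $x$ consists of a subdivision of the tangent cone at $x$ into unimodular cones, a smooth, compact surface $S_x$, a space $H_x\supset H^2(S_x,\RR)$ as in (\ref{zar.cor}), and a class $C_\xi\in H_x$ for every ray $\xi$ that is not free. (We identify rays with their primitive vectors.) We require the following.
\begin{enumerate}
\item For $\xi\neq\xi'$, the number of cones spanned by $\xi$ and $\xi'$ is $C_\xi\cdot C_{\xi'}$.
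\item $C_\xi^2=s(\xi;w_1,\dots,w_k)$, where the $w_j$ are the rays adjacent to $\xi$, and $(K_{S_x}+C_\xi)\cdot C_\xi=2\gamma-2$.
\item Except for the vertical edges that start at $x$, the $C_\xi$ are the components of an snc curve, called the {\it boundary.}
\end{enumerate}
Let $f$ be linear on the cones. If its slope along every free ray is 0 (resp.\ 1), we set
$$
D_x(f):=\tsum\,(\partial_\xi f)\,C_\xi
\qquad\bigl(\mbox{resp.\ } K_x(f):=K_{S_x}+\tsum\,(1-\partial_\xi f)\,C_\xi\bigr).
$$
By (1--2),
$$
D_x(f)\cdot C_\xi=\deg_\xi f\quad\mbox{and}\quad K_x(f)\cdot C_\xi=d_\xi(f).
\eqno{(\ref{loc.defn}.4)}
$$
Inserting the ray $\xi+\xi'$ into a cone corresponds to blowing up a point of $C_\xi\cap C_{\xi'}$, or a general point of $C_\xi$ if $\xi'$ is free.
\end{defn}

\begin{say}[Constructing local surfaces]\label{loc.say}
The {\it carrier} of $x$ is the cell that contains $x$ in its relative interior. If we ignore the sheets whose base contains $x$, we get a {\it basic} local surface as follows.
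\begin{enumerate}
\item At a vertex of $\Sigma$ we take $(V_i,D_i)$.
\item On an edge we take a $\PP^1$-bundle over a curve of genus $\gamma$. The boundary consists of 2 disjoint sections with self-intersections $\pm s$, and $k$ fibers.
\item In a face we take a smooth, projective, toric surface.
\end{enumerate}
We also allow blow-ups of nodes of the boundary. In cases (2--3) the torus action shows that every curve of negative self-intersection is in the boundary.

Suppose next that a sheet ends at $x$ with a free side, and that its base leaves $x$ in the direction $\xi$. We subdivide to make $\xi$ a ray, and blow up a general point of $C_\xi$. This adds the cone $\langle\xi,\mu\rangle$, subdivided by $\xi+\mu$. After any further subdivision, the curves of the rays inside $\langle\xi,\mu\rangle$ can be contracted back to that point.
\end{say}

\section{Twisting the canonical class}\label{sec.4}

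A {\it corner} of a concave, piecewise linear function on a cell is a vertex of one of its domains of linearity. An interior point of a side of a face is a corner iff the restriction to that side is not linear there.

\begin{prop}\label{delta.prop}
By adding finitely many sheets and vertical edges to $\Sigma$, we can get a complex $\Sigma^+$, a continuous function $\delta:\Sigma^+\to[0,\infty)$, and finitely many points, called {\em nodes,} with the following properties.
\begin{enumerate}
\item On each cell, $\delta$ is concave and piecewise linear with integer slopes, and its corners are nodes. The union $G$ of the edges and of the segments along which $\delta$ bends contains the bases of all sheets.
\item The new cells have positive integer {\em multiplicities;} we give the cells of $\Sigma$ multiplicity $\infty$. A sheet has the same multiplicity as the vertical edges that are its sides, and smaller multiplicity than the cell to which it is attached.
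\item $\partial_\mu\delta\geq 1$ on the new cells, with equality on free sides. Near the interior of the base of a sheet of multiplicity $n$, the function $\delta$ is linear on the sheet and $\partial_\mu\delta=n+1$.
\item At each node $x$ we have a local surface, built as in (\ref{loc.say}), with extra classes for the vertical edges that start at $x$. The function $\delta$ is linear on its cones.
\item The classes $P_x:=K_x(\delta)$ satisfy $P_x^2\geq 0$ and $P_x\cdot C_\xi\geq 0$ for every $\xi$. At the vertex of $Y$ we have $P_x^2=c$.
\end{enumerate}
\end{prop}

\begin{say}[The construction]\label{constr.say}
At {\it level} $r$ we have a finite complex and a continuous function $\delta$ with values in $[0,r]$. It is concave and piecewise linear on each cell, the set $U:=(\delta<r)$ is relatively compact, and (\ref{delta.prop}.1--5) hold on $U$.

Some of the sheets are still {\it open.} An open sheet is a quadrant $\langle\nu,\mu\rangle$ such that $\partial_\nu\delta\geq 1$ on its intersection with $U$. Its base is glued only up to its {\it tip,} the point where $\delta$ reaches $r$.

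The {\it pieces} of a cell $\tau$ are the affine functions that agree with $\delta$ on a nonempty open subset of $\tau\cap U$. Let $\delta_\tau$ be their minimum, or $\infty$ if there are none. Thus $\delta|_\tau=\min\{\delta_\tau,r\}$. By (\ref{delta.prop}.3), $\delta_\tau$ is linear on free sides.

We start at level 0 with $\Sigma$, and with the vertex of $Y$ as the only new node. We pass to the next level in five steps.
\medskip

(\ref{constr.say}.1) {\it New nodes.} Every corner of a $\delta_\tau$ with value $r$ is a new node.

Next let $\tau$ be a face such that $Q:=\tau\setminus U$ is 2-dimensional, and $J$ a side of $Q$ that is contained in $\bar U$. Let $\ell_J$ be the affine function that equals $r$ on $J$ and has lattice slope 1 into $Q$. If $\ell_J$ is not a piece of $\tau$, then the endpoints of $J$ are also new nodes. No new node lies on a free side, since the piece next to a free side has vertical slope 1.

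If the tip of an open sheet is a new node, we {\it cut} the sheet along the vertical line over the tip, and this line becomes a free side. The discarded part is disjoint from $U$, so nothing was attached to it.
\medskip

(\ref{constr.say}.2) {\it Slopes at a new node $x$.} The sheets whose base contains $x$ are exactly the ones just cut at $x$. Build a local surface as in (\ref{loc.say}), adding these sheets in the order of decreasing multiplicity. Subdivide so that $\delta$ is linear on the cones.

Call a ray $\xi$ {\it inward} if $\partial_\xi\delta<0$, and {\it level} if it is not inward but adjacent to an inward ray. The other non-free rays are {\it outward.} By (\ref{delta.prop}.3), $\delta$ is constant in all directions close to a free ray. After further subdivision we may thus assume that free rays are adjacent only to outward rays, and that no 2 level rays are adjacent. Set
$$
\Delta:=\tsum\,(1-\partial_\xi\delta)\,C_\xi,
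\quad\mbox{summing over the inward and level rays.}
$$
At level 0 we have $\Delta=0$. Otherwise $x\in\bar U$, so there is an inward ray. Its coefficient is $\geq 2$, so $\Delta$ is non-reduced.

If $\xi$ is level, then $(K_{S_x}+\Delta)\cdot C_\xi\geq 2\gamma-2+2\geq 0$. If $\xi$ is inward, then $(K_{S_x}+\Delta)\cdot C_\xi=d_\xi(\delta)$. This is 0 unless $\xi$ is tangent to $G$. In that case, follow $G$ to the next node $y\in U$. Since $d(\delta)$ is constant along the way, it equals $P_y\cdot C_{-\xi}\geq 0$.

So (\ref{zar.cor}) applies, with $D$ the boundary, and gives
$$
K_{S_x}+\Delta=P+\tsum\,c_\xi C_\xi+\tsum\,n_\beta e_\beta.
$$
We give $\delta$ the slope $1+c_\xi$ along each outward ray $\xi$, and the slope 1 along the free rays. For each $\beta$ we create a vertical edge at $x$, with class $e_\beta$, multiplicity $n_\beta$ and slope $n_\beta+1$. For each outward ray $\xi$, we join this edge to $\xi$ by $e_\beta\cdot C_\xi$ open sheets $\langle\xi,\mu\rangle$ of multiplicity $n_\beta$. Using these rays $\xi$ as the $w_j$, we set $s=-1$ for the new edge.

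Extend $\delta$ linearly to the cones. By (\ref{zar.cor}) we have a local surface, and $K_x(\delta)=P$. This proves (\ref{delta.prop}.5) at $x$. For a ray $\rho$ in the interior of a face, (\ref{sheet.defn}.1) becomes
$$
\bend_\rho\delta=P\cdot C_\rho+\tsum\,(\mbox{multiplicities of the sheets attached along }\rho).
\eqno{(*)}
$$
Thus $\delta$ is concave near $x$ on every face, and the new bases lie in $G$.

Suppose that $x$ is an interior point of an edge or a face, and that $S_x$ has a ruling with sections $C_{\pm\nu}$ and all other boundary curves in fibers. If $\phi$ is the class of a fiber, then
$$
0\leq P\cdot\phi=-\partial_\nu\delta-\partial_{-\nu}\delta-\tsum\,n_\beta\,(e_\beta\cdot\phi),
\quad\mbox{and}\quad e_\beta\cdot\phi\geq 0.
\eqno{(**)}
$$
In particular, $\delta$ is also concave on the edges.
\medskip

(\ref{constr.say}.3) {\it Multiplicities.} Let $\tau$ be a sheet of multiplicity $n$ that was cut at $x$, with cone $\langle\xi,\mu\rangle$. Write the rays inside this cone as $\rho=a_\rho\mu+b_\rho\xi$. As we go from $\xi$ to $\mu$, the derivative $\partial_\mu\delta$ drops from $n+1$ to 1. Hence
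$$
n=\tsum_\rho\, b_\rho\bend_\rho\delta.
\eqno{(***)}
$$
By $(*)$, every new sheet attached to $\tau$ has multiplicity $\leq n$.

Suppose that equality holds for a sheet along $\rho$. Then $b_\rho=1$, there are no other sheets attached to $\tau$ at $x$, and no other bends. The curves of the rays inside the unimodular cone $\langle\rho,\mu\rangle$ are orthogonal to $P$ and to all the $e_\beta$. Contract them. Then let this cone of $\tau$ take over the role of the new sheet. That is, we drop the new sheet, glue the free side of $\tau$ to the new vertical edge, and set $\partial_\mu\delta=n+1$ on $\langle\rho,\mu\rangle$. We still have a local surface with $K_x(\delta)=P$, and now $\delta|_\tau$ is linear near $x$. After these changes, the new sheets attached to cut sheets satisfy (\ref{delta.prop}.2).

The other new sheets are attached to cells that have the same multiplicity as the carrier of $x$. There is nothing to check at the vertices of $\Sigma$. At all other nodes we claim that every $e_\beta$ meets $C_\rho$ positively for some ray $\rho$ inside a cut sheet. Indeed, otherwise $e_\beta$ is the pull-back of an effective divisor on the basic surface, with square $-1$ and with nonnegative degree on all boundary curves. This is impossible, since all negative curves are in the boundary.

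Therefore $n_\beta$ is at most the multiplicity of a cut sheet, which is less than the multiplicity of the carrier. This proves (\ref{delta.prop}.2).
\medskip

(\ref{constr.say}.4) {\it Crossing level $r$.} We have extended $\delta|_{\bar U}$ near the new nodes. Along the sides $J$ in (\ref{constr.say}.1) we extend it by $\ell_J$, and near the remaining points of $\bar U\setminus U$ by the old pieces. These rules agree near the nodes: an outward ray adjacent to a level ray has slope 1 by (\ref{zar.cor}.1).

Truncate at $r+\epsilon$, for small $\epsilon>0$. We get a function that is locally concave, hence concave, on every cell. At a new node in an old sheet, the direction $\mu$ is not tangent to $\bar U$, so the new slope in this direction is positive. By concavity, all new pieces have $\partial_\mu\geq 1$. The same applies to $\partial_\nu$ on open sheets.
\medskip

(\ref{constr.say}.5) {\it The next level.} Recompute the $\delta_\tau$ using the new pieces, and let $r'$ be the smallest value $>r$ taken by any of them at a corner. Replace $\delta$ by $\min\{\delta_\tau,r'\}$ on each $\tau$. These functions agree on common sides, since they agree up to $r+\epsilon$ and have no corners with values between $r$ and $r'$. For the same reason, we can continue to glue the bases of the open sheets along $G$, up to the value $r'$. We are now at level $r'$.

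If there is no such $r'$, we stop, set $\delta|_\tau:=\delta_\tau$, and glue the open sheets along their entire bases. Since $\Sigma$ is connected, all of its vertices are nodes by then, so $\delta$ is finite everywhere.
\end{say}

\begin{say}[Termination]\label{term.say}
In order to prove (\ref{delta.prop}), it remains to show that the construction stops. Every level has a new node, so we need to bound the number of nodes.
\medskip

(\ref{term.say}.1) {\it Each cell acquires only finitely many pieces.} A sheet is cut at most once, so we may assume that the cell has its final shape. On an edge, or on a side of a face, $U$ grows from the endpoints. The slopes in the direction of growth are nonnegative integers, and they drop at each corner. So there are only finitely many corners there. Thus only finitely many pieces of a face are used along its sides.

Let $p$ be a general point of a face and $w$ a lattice vector such that the half line $p-\RR_{\geq 0}w$ leaves the face, say at $q$. Then $\partial_w\delta(p)\leq\partial_w\delta(q)$ by concavity, and the right side takes only finitely many values. On a triangle this applies to every $w$. On a sheet it applies to $\mu$ and $\nu$, and also to $-\nu$ if the sheet was cut. Since $\partial_\mu\geq 1$ on all sheets and $\partial_\nu\geq 1$ on the open ones, the gradients of the pieces are bounded. They are integral, and different pieces of a concave function have different gradients. This proves the claim.
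\medskip

(\ref{term.say}.2) By (\ref{constr.say}.3), no new cell has larger multiplicity than those created at the vertices of $\Sigma$. So we can use descending induction on $n$. Assume that there are only finitely many cells of multiplicity $>n$. We show that they carry only finitely many nodes. The cells of multiplicity $n$ are created at these nodes, so this completes the induction, and the case $n=0$ finishes the proof.

By (\ref{term.say}.1), these cells have finitely many corners, and the rest of $G$ in them consists of finitely many open segments $I$. Let $x$ be a node carried by one of these cells, but not one of their corners. By (\ref{constr.say}.1), $x$ is then the tip of a sheet in which $\delta$ bends along an inward or level ray. So $x$ lies on one of the $I$. Moreover, there is such a bend in one of the sheets that are attached directly along $I$, since $\delta$ bends along bases.

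Let $\nu$ be the tangent vector of $I$ along which $\delta$ increases. The surface $S_x$ has a ruling with sections $C_{\pm\nu}$, and $\delta$ is linear on $I$. By $(**)$, each $e_\beta$ is supported in a fiber. By (\ref{constr.say}.3), this is the fiber through the point of $C_{-\nu}$ that was blown up for some sheet $\tau$ attached along $I$. Only one component of this fiber is not in the boundary, and only this component meets $C_\nu$. Thus $\tau$ gives rise to at most one $e_\beta$, and then $e_\beta\cdot C_\nu=1$.

By $(***)$, $n_\beta$ is at most the multiplicity of $\tau$. It is strictly smaller if $\delta$ bends in $\tau$ along an inward or level ray. Therefore the sum of the multiplicities of the sheets attached along $I$ drops at $x$. This can happen only finitely many times. \qed
\end{say}

\section{Removing the sheets}\label{sec.5}

\begin{say}[Balanced families]\label{bal.say}
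The nodes divide $G$ into finitely many segments and half lines. A family $M=(M_x\in H_x)$, indexed by the nodes, is {\it balanced} if $M_x\cdot C_\xi=0$ whenever $\xi$ is not tangent to $G$, and the degrees at the 2 ends of each bounded segment $I\subset G$ agree. We write $\deg_IM$ for the degree along $I$, and $M\cdot M':=\sum_xM_x\cdot M'_x$.

Let $f$ be a continuous function that is linear on the segments of $G$ and on the components of its complement. By (\ref{loc.defn}.4), $D(f)$ is balanced if $f$ has slope 0 on the free sides, and $K(f)$ is balanced if it has slope 1. For balanced $M$ we have
$$
M\cdot D(f)=\tsum_I\,(\partial_{\nu_I}f)\deg_IM,
\eqno{(\ref{bal.say}.1)}
$$
where $I$ runs through the half lines of $G$ and $\nu_I$ points to infinity. Indeed, the contributions of the 2 ends of a bounded segment cancel.

Define a function $A$ by $A=0$ on $\Sigma$ and $A(u,v)=A(u)+v$ on sheets and vertical edges. Set $\kappa:=K(A)$. Since $A$ is linear on every cell, (\ref{sheet.defn}.1) gives that
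$$
\kappa_x\cdot C_\rho=0\quad\mbox{for every ray $\rho$ in the interior of a face.}
\eqno{(\ref{bal.say}.2)}
$$
By (\ref{delta.prop}.3) we have $\delta\geq A$, so $\delta-A$ has nonnegative slope on every half line. Since $\kappa-P=D(\delta-A)$, we conclude from (\ref{bal.say}.1) and (\ref{delta.prop}.5) that
$$
P\cdot\kappa\geq P\cdot P\geq c.
\eqno{(\ref{bal.say}.3)}
$$
\end{say}

\begin{say}[Proof of (\ref{num.thm})]\label{num.pf}
We remove the new cells in the order of increasing multiplicity, while keeping a balanced family $M$ such that $M\cdot M\geq c$ and $M\cdot\kappa\geq c$. We start with $M=P$. On the remaining cells we keep $G$ and the nodes unchanged.

Let $n<\infty$ be the smallest multiplicity that is still present. Nothing is attached to the cells of multiplicity $n$, so the local surfaces carried by them are basic.
\medskip

(\ref{num.pf}.1) Let $\tau$ be a sheet of multiplicity $n$. At an interior node $x$ the surface is toric, so $\sum_\rho(M_x\cdot C_\rho)\rho=0$. Therefore there is a continuous function $f$ on $\tau$, linear off $G$, such that $\deg_If=-\deg_IM$ for every segment $I$ in the interior of $\tau$. It is unique up to an affine function, and it is linear on the base by (\ref{delta.prop}.3).

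Normalize $f$ to be 0 on the base and bounded on one vertical side. Then it is bounded on every vertical line. On a free side $f$ is linear, hence 0. Let $x$ be a node in the interior of a vertical side of $\tau$. The rays inside $\tau$ give a full fiber $\phi$ of $S_x$, and summing their degrees with multiplicities gives
$$
\partial_\mu f+\partial_{-\mu}f=-M_x\cdot\phi.
$$
These equations, together with the normalization, determine $f$ on the vertical edge. Hence the functions on the different sheets agree on common sides. Extend $f$ by 0 to the rest of the complex, and set $M':=M+D(f)$. It is balanced, and it has degree 0 on all rays inside the sheets of multiplicity $n$.
\medskip

(\ref{num.pf}.2) The only half lines of $G$ on which $f$ can be non-constant lie inside the quadrants of multiplicity $n$, and are not parallel to their sides. Thus $M'\cdot\kappa=M\cdot\kappa$ by (\ref{bal.say}.1--2). On such a half line $\deg_I(M+M')=-\deg_If$. So the contribution of a quadrant to $M'\cdot M'-M\cdot M=(M+M')\cdot D(f)$ is
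$$
-\tsum_\rho\, f_\infty(\rho)\deg_\rho f_\infty,
\quad\mbox{where}\quad f_\infty(w):=\lim_{t\to\infty}\tfrac1tf(tw).
$$
The function $f_\infty$ vanishes on both sides of the quadrant. Hence this number is minus the self-intersection of an exceptional divisor on a toric blow-up of $\CC^2$, so it is nonnegative. Thus $M'\cdot M'\geq M\cdot M$.
\medskip

(\ref{num.pf}.3) Let $x$ be a node whose carrier has multiplicity $n$. If the carrier is a sheet, then $M'_x=\kappa_x=0$. If it is a vertical edge, then it is a side of some sheet, since otherwise it carries no nodes. So $M'_x$ and $\kappa_x$ are orthogonal to all components of all fibers, hence they are multiples of $\phi$. In both cases $x$ contributes 0 to $M'\cdot M'$ and to $M'\cdot\kappa$, and we discard it.

At the other nodes, we forget the classes of the vertical edges of multiplicity $n$, and contract the curves of the rays inside the sheets of multiplicity $n$. These curves are orthogonal to $M'_x$, to $\kappa_x$ and to the classes of the remaining vertical edges. So all of these descend to the contracted surface. We get the required family on the complex without the cells of multiplicity $n$.
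\medskip

(\ref{num.pf}.4) Eventually only $\Sigma$ is left. We repeat (\ref{num.pf}.1) for the triangles, normalizing $f$ to be 0 at the vertices of $\Sigma$. On the edges, $f$ is determined by the equations $\partial_\nu f+\partial_{-\nu}f=-M_x\cdot\phi$. We use these to define $f$ also on the edges that are not sides of any triangle.

There are no half lines now, so adding $D(f)$ changes neither $M\cdot M$ nor $M\cdot\kappa$. The new family is 0 inside the triangles. Inside an edge it is a multiple of the fiber, so its degree is constant along the edge. As before, only the vertices contribute to the 2 sums. At the vertex of $V_i$, both classes descend to $V_i$, and $\kappa$ becomes $K_{V_i}+D_i$.

Finally let $M_i$ be the orthogonal projection to $H^2(V_i,\RR)$. This does not change the intersection numbers with curves or with $K_{V_i}+D_i$. It does not decrease the square, since the kernel is negative definite. \qed
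\end{say}

\section{1-parameter families}\label{sec.6}

We need 2 ways of simplifying a degeneration.

\begin{lem}\label{fib.lem}
Let $g:X\to\dd$ be a degeneration such that $X_0$ has a component of general type. Let $B\to\dd$ be projective, with $B$ irreducible, and $h:X\map B$ a dominant meromorphic map over $\dd$. Then there is a degeneration with a central component of general type, whose smooth fibers are connected components of smooth fibers of a smooth model of $h$.
\end{lem}

Proof. Let $Y$ be the given component. By flattening \cite{Hir75} and resolution, after modifying $X$ and $B$ we may assume that both are smooth, $h$ is a morphism, and $h(Y)$ is a divisor. The components of a general fiber of $Y\to h(Y)$ are of general type by easy addition. Take a general small disc in $B$ that meets $h(Y)$ transversally at a general point. Its preimage is smooth. A suitable connected component of it, with its Stein factorization, is the required degeneration. \qed

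\begin{lem}\label{contr.lem}
Let $g:X\to\dd$ be a degeneration of surfaces and $E\subset X$ a prime divisor such that $E_s$ is a $(-1)$-curve for $s\neq 0$. Then there is a bimeromorphic map $X\map X'$ to another degeneration that contracts the $E_s$, but none of the components of $X_0$.
\end{lem}

Proof. After blow-ups over $0$, we may assume that $E+X_0$ has snc support. Blowing up the components $C_i$ of $E\cap X_0$ once more, we get components $W_i\subset X_0$ such that $W_i|_E=C_i$. Since $-E$ has degree 1 on $E_s$, Zariski's lemma gives an effective divisor $W=\sum b_iW_i$ and an $m>0$ such that $W-mE$ is ample on $E\to\dd$.

Blow up the ideal $\OO_X(-mE)+\OO_X(-W)$. The birational transform $E'$ of $mE$ is a Cartier divisor isomorphic to $mE$. Its conormal bundle is the restriction of $\OO_X(W-mE)$, hence relatively ample. For $k\gg 1$, all positive powers of the conormal bundle of $kE'$ have vanishing $R^1g_*$. These are the assumptions of the blowing down theorem \cite[Thm.2]{Fuj75}, so $kE'$ can be contracted to $\spec_{\dd}g_*\OO_{kE'}$. Over $s\neq 0$ this is the usual contraction of $E_s$. It remains to resolve the singularities over $0$. \qed

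\begin{say}[Proof of (\ref{main.thm})]\label{main.pf}
The plurigenera of $X_s$ are independent of $s\neq 0$ by \cite{Iit70}. If the $X_s$ are of general type, then a relative pluricanonical map shows that $g$ is Moishezon \cite[Cor.20]{Kol22}. So we need to exclude Kodaira dimensions $1$, $0$ and $-\infty$.

A base change, followed by a resolution, replaces $Y$ by a generically finite cover, which is still of general type. By \cite{KKMS73}, we may thus assume, whenever needed, that $X_0=\cup V_i$ is reduced and snc. We may also assume that $X$ retracts to $X_0$. By the Mayer--Vietoris spectral sequence, classes $M_i$ that satisfy (\ref{num.thm}.1) come from a class $M\in H^2(X,\RR)$. Since $X_s$ is homologous to $X_0$ and $K_X|_{V_i}=K_{V_i}+D_i$, (\ref{num.thm}) gives an $M$ such that
$$
(M|_{X_s})^2>0\quad\mbox{and}\quad (M|_{X_s})\cdot K_{X_s}>0.
\eqno{(\ref{main.pf}.1)}
$$

(\ref{main.pf}.2) {\it Kodaira dimension 1.} Apply (\ref{fib.lem}) to a relative pluricanonical map. We get a degeneration of elliptic curves with a component of genus $\geq 2$, which is impossible.
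\medskip

(\ref{main.pf}.3) {\it Kodaira dimension 0.} Choose a section of $\omega_X^m$ that does not vanish identically on the smooth fibers. Its zero divisor contains all $(-1)$-curves of the $X_s$. After a base change, its horizontal components have irreducible fibers over $s\neq 0$. If $X_s$ is not minimal, then (\ref{contr.lem}) applies to one of them. Repeating this, we may assume that $X_s$ is minimal. Then $K_{X_s}$ is numerically trivial, contradicting (\ref{main.pf}.1).
\medskip

(\ref{main.pf}.4) {\it Kodaira dimension $-\infty$.} By (\ref{main.pf}.1), $X_s$ is not of class VII. So it is birationally ruled, $b^+(X_s)=1$, and the orthogonal complement of $M|_{X_s}$ is negative definite. We claim that $H^0(X_0,\omega_{X_0})=0$. This needs an argument, since the $V_i$ are not yet known to be K\"ahler.

Let $\sigma$ be a section, and $\sigma_C$ its residue along a double curve $C$. This is a 1-form with at worst simple poles at the triple points. Let $\lambda\subset C$ be a simple loop that avoids the triple points. Near $\lambda$ the map $g$ is locally given by $xy$, and the vanishing circles over $\lambda$ form a torus $T\subset X_s$. It can be moved off itself, and it is homologous to 0 in $X$. Thus $T^2=M\cdot T=0$, and so $T$ is 0 in $H_2(X_s,\RR)$.

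On the other hand, $\omega_{X_0}$ is the top term of the complex $\Omega^\bullet_{X/\dd}(\log X_0)|_{X_0}$, which is quasi-isomorphic to the complex of nearby cycles \cite[Sec.2]{Ste76}. This is a local statement on $X_0$, so it needs no K\"ahler assumption. Hence $\sigma$ defines a class in $H^2(X_s,\CC)$. Near $\lambda$ this is the class of $\pm\sigma_C\wedge dx/x$, so its value on $T$ is $\pm2\pi i\int_\lambda\sigma_C$. Thus all periods of $\sigma_C$ vanish, and $\sigma_C=0$.

So $\sigma$ restricts to a holomorphic 2-form on each $V_i$. If one of these is nonzero, then its real and imaginary parts, extended by 0, satisfy (\ref{num.thm}.1). They span a positive definite plane in $H^2(X_s,\RR)$, which is impossible. This proves the claim.

By duality $H^2(X_0,\OO_{X_0})=0$, hence $H^2(X,\OO_X)=0$. We may take $M$ to be rational, and then a multiple of it is the Chern class of a line bundle on $X$. On each $X_s$, this line bundle or its dual is big. So one of its powers gives a birational map on uncountably many fibers, and $g$ is Moishezon by \cite[Lem.19]{Kol22}.

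By the Chow lemma \cite{Hir75}, $X$ is then dominated by a projective degeneration of ruled surfaces. All components of its central fiber are ruled by Matsusaka's theorem \cite[Sec.IV.1]{Kol96}. But one of them is birational to $Y$, a contradiction. \qed
\end{say}

\begin{say}[Proof of (\ref{high.cor})]
Let $h:X'\to B$ be the smooth model of $X\map\dd\times\PP^{n-2}$ given by (\ref{fib.lem}); here $B$ is projective over $\dd$. By (\ref{main.thm}), some connected component of a smooth fiber of $h$ is a surface of general type. Since $X'$ is connected, the same holds for all of them \cite{Iit70}.

Thus $X'\map\PP_B(h_*\omega_{X'}^m)$ is bimeromorphic onto its image for $m\gg 1$. The image is projective over $\dd$, so $g$ is Moishezon. Now pass to a projective degeneration that dominates $X$. Its central fiber has a component of general type, hence its smooth fibers are of general type by \cite[Sec.VI.4]{Nak04}. \qed
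\end{say}

\end{document}
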